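# Small-time global exact controllability of the Korteweg–de Vries equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on a bounded interval of any length can be steered from any $L^2$ state to any other, in any positive time, by boundary controls acting at one endpoint only. We deduce that KdV on the torus is globally exactly controllable in any positive time by a force supported in any open set. This answers a question of Laurent, Rosier and Zhang. The proof uses a high-frequency wave, which makes the uncontrolled endpoint behave like a moving wall, and a train of fast solitons, which carries this wall past the initial state.

## 1. Introduction

All states and controls are real-valued. Consider
$$y_t+y_x+y_{xxx}+yy_x=0 \tag{1}$$
on $(0,T)\times(0,L)$, with boundary controls
$$y(t,0)=h_0(t),\qquad y(t,L)=h_1(t),\qquad y_x(t,L)=h_2(t). \tag{2}$$
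This is the basic model in the boundary control of dispersive waves. Capistrano-Filho, Pazoto and Rosier [CPR] take it as the prototype for their study of a Boussinesq system. Their nonlinear results, like those known for (1)–(2), are perturbative. Here we treat arbitrary states and arbitrary times for (1)–(2).

### Previous results

*Local results.* Rosier [R97] proved local exact controllability with $h_2$ alone, for $L$ outside a discrete set of critical lengths. Zhang [Z99] proved local exact controllability near smooth solutions with all three controls. Other choices of controls are treated in [R04, GG08, GG10], and critical lengths in [Ce07, CC09, CKN, NX, ZL]. See also the surveys [RZ09, Ce14].

*Large data and large time.* On $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider
$$u_t+u_{xxx}+uu_x=f, \tag{3}$$
with $f$ supported in an open set. Russell and Zhang [RZ96] proved local exact controllability. Laurent, Rosier and Zhang [LRZ] proved global exact controllability in a time that depends on the size of the data. They wrote: "Whether the time $T$ can be chosen independent of the size of $u_0$ and $u_1$ is an interesting open question."

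*Large data and small time.* Chapouly [Ch] proved small-time global exact controllability with four controls: $h_0,h_1,h_2$, and a force in (1) acting on the whole interval. Gagnon [Ga] used solitons to prove a small-time Lagrangian result, in which the fluid particles are driven out of the interval. To my knowledge, small-time global controllability of (1)–(2) was open, even with all three controls and target zero.

### New results

Let $\mathcal X_T=C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$.

**Theorem 1.** *Let $L>0$, $T>0$ and $y_0,y_1\in L^2(0,L)$. There exist a piecewise smooth $h_1\in H^{1/3}(0,T)$ and $h_2\in L^2(0,T)$ such that (1)–(2), with $h_0=0$ and $y(0)=y_0$, has a unique solution $y\in\mathcal X_T$, and $y(T)=y_1$.*

*The same holds with the roles of $h_0$ and $h_1$ exchanged.*

**Theorem 2.** *Let $s\ge0$ and $T>0$, and let $\omega\subset\mathbb T$ be open and nonempty. Let $u_0,u_1\in H^s(\mathbb T)$ have the same mean. There exists $f\in L^2(0,T;H^s(\mathbb T))$, with zero spatial mean and spatial support in a compact subset of $\omega$, such that the solution of (3) with $u(0)=u_0$ satisfies $u(T)=u_1$.*

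In [LRZ] the force has the form $g\,(h-\int gh)$, with $g\ge 0$ smooth and $\omega=\{g>0\}$. Taking $h=f/g$, Theorem 2 answers their question affirmatively.

The Dirichlet control in Theorem 1 cannot be dropped, for any $L$ or $T$. Indeed, Zhuo and Liu [ZL, Lemma 3.1] showed that, when $h_0=h_1=0$, no Dirichlet eigenvalue of $-\partial_x^2-y/6$ can cross $1/4$. A large negative constant therefore cannot be steered to a large positive one.

We do not treat the case $h_2=0$ or the Boussinesq system of [CPR], and we give no bound on the cost of the controls.

### Plan of the proof

Call a curve $X(t)$ a *particle* of a solution $v$ of (1) if
$$X'(t)=\tfrac13 v(t,X(t)).$$

1. We place the initial state and the target side by side on the real line. By adding fast solitons, we make a particle travel from one to the other in a very short time, with $X'>0$ (Section 3).
2. Given such a particle, a high-frequency wave produces a solution with $y(t,0)=0$ whose first and last states are close to those of $v(t,X(t)+x)$ (Section 4).
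3. A local controllability result removes the errors at both ends (Sections 5 and 6).

The use of a large auxiliary trajectory is in the spirit of Coron's return method [Co]. Moving particles by solitons appears in [Ga]. The fact that high frequencies translate low frequencies in the modified KdV equation underlies Molinet's ill-posedness results [Mo].

## 2. Standard facts

Write $P=\partial_t+\partial_x^3$. On a closed rectangle, "smooth" means $C^\infty$ up to the boundary. The inequality $\|z\|_\infty^2\le C\|z\|_{L^2}\|z\|_{H^1}$ gives
$$\mathcal X_T\subset L^4_tL^\infty_x\cap L^6_{t,x},\qquad \|(yz)_x\|_{L^1_tL^2_x}\le CT^{1/4}\|y\|_{\mathcal X_T}\|z\|_{\mathcal X_T}, \tag{4}$$
with $C$ uniform for bounded $T$. We use the following results from [R97, BSZ].

**(W1)** Let $z(0)\in L^2$, $f\in L^1_tL^2_x$ and $(h_0,h_1,h_2)\in H^{1/3}\times H^{1/3}\times L^2$. The equation $Pz=f$ with boundary conditions (2) has a unique mild solution $z\in\mathcal X_T$, with a trace $z_x(\cdot,0)\in L^2(0,T)$. Both depend continuously on the data. Smooth compatible data give smooth solutions.

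By (4), the linear problem remains well posed after adding a term $(az)_x$ or $az_x$ with $a\in\mathcal X_T$.

A *trajectory* is a solution $y\in\mathcal X_T$, in the sense of (W1), of $Py=-y_x-yy_x$. By (4), it is determined by its data. By the implicit function theorem, nearby data also give trajectories, which depend smoothly on the data. Trajectories can be concatenated, since $H^{1/3}$ allows jumps. By (W1) and density, the *reflection* $y(T-t,L-x)$ of a trajectory is a trajectory.

**(W2)** Let $j\ge0$ be an integer and $y_0\in H^j(0,L)$. Suppose the boundary data are smooth and compatible with $y_0$ at the level $H^j$. Then the trajectory exists on $[0,T]$, belongs to $C_tH^j\cap L^2_tH^{j+1}$, and depends continuously on such $y_0$ in these norms. Compatibility prescribes finitely many derivatives of the boundary data at $t=0$. There is no condition for $j=0$, and only the Dirichlet values must match for $j=1$.

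### The Lax pair and the Miura map

For a smooth solution $y$ of (1) on a rectangle, put $q=y/6+1/4$. For every $\lambda\in\mathbb R$, equation (1) is the compatibility condition of the Lax system [La]
$$\psi_{xx}=(\lambda-q)\psi,\qquad \psi_t=q_x\psi-(y/3+4\lambda)\psi_x. \tag{5}$$
Thus (5) has a unique smooth solution with prescribed $(\psi,\psi_x)$ at one point. Where $\psi\neq0$, the function $w=\psi_x/\psi$ satisfies
$$w_x=\lambda-q-w^2,\qquad w_t=q_{xx}-2q_xw-(y/3+4\lambda)(\lambda-q-w^2). \tag{6}$$
Set
$$c=\lambda-\tfrac14,\qquad \Phi(w)=2w^3-(6c+1)w,\qquad \mathcal M(w)=6(c-w_x-w^2).$$
Then (6) says that $y=\mathcal M(w)$ and that $w$ solves the modified KdV equation
$$Pw=\partial_x\Phi(w). \tag{7}$$
Conversely, for any smooth $w$, the function $y=\mathcal M(w)$ satisfies Miura's identity [Mi]
$$y_t+y_x+y_{xxx}+yy_x=-6(\partial_x+2w)\big(Pw-\partial_x\Phi(w)\big).$$
So $\mathcal M$ maps solutions of (7) to solutions of (1). Since $\Phi$ is odd, $\mathcal M(-w)=\mathcal M(w)+12w_x$ is then also a solution. This is the classical Darboux transformation.

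## 3. Moving a particle with solitons

Let $Q=[0,\tau]\times J$, where $J=[x_-,x_+]$.

**Lemma 3.** *Let $y$ be a smooth solution of (1) on $Q$. For all large $\kappa$, system (5) with $\lambda=\kappa^2$ has positive solutions $\chi_\pm$ such that $w_\pm=\partial_x\log\chi_\pm$ satisfy, uniformly on $Q$,*
$$w_\pm=\pm\kappa+O(\kappa^{-1}),\qquad \partial_xw_\pm=O(\kappa^{-1}).$$

*Proof.* Write $w=\pm(\kappa-q/(2\kappa))+\kappa^{-2}e$ and let $M=1+\max_Q|q_x|$. As long as $|e|\le M$,
$$\kappa^2-q-w^2=\mp2e/\kappa+O(\kappa^{-2}),$$
and (6) becomes
$$e_x=\mp\kappa\,(2e-q_x/2)+O(1),\qquad e_t=\pm\kappa^3(8e-2q_x)+O(\kappa^2).$$
For the upper sign and large $\kappa$, the interval $|e|\le M$ is therefore invariant as $x$ increases and as $t$ decreases. Take the solution of (5) with $\chi_+=1$ and $e=0$ at $(\tau,x_-)$. Follow it first backward in $t$ along $x=x_-$, and then forward in $x$. We get $|e|\le M$ throughout $Q$. In particular $w_+$ does not blow up, so $\chi_+$ does not vanish.

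For the lower sign, start at $(0,x_+)$ and reverse both directions. The bound on $\partial_xw_\pm$ follows from (6). ∎

A *chain of length $N\ge0$* for $y$ is a family of particles $Z_0<\dots<Z_N$, defined on $[0,\tau]$ with values in the interior of $J$, such that:

- $Z_j'>0$ on $[0,\tau]$ for every $j$;
- $Z_0(0),\dots,Z_N(0)$ are consecutive zeros of a nontrivial solution of $\psi''+q(0,\cdot)\psi=0$.

The next lemma says that one fast soliton carries each particle of a chain to the position of the next one.

**Lemma 4.** *Let $y$ be a smooth solution on $Q$ with a chain $(Z_j)$ of length $N\ge1$, and let $\varepsilon>0$. There is a smooth solution $\tilde y$ on $Q$ with a chain $(X_j)$ of length $N-1$ such that $Z_j<X_j<Z_{j+1}$ and*
$$|X_j(0)-Z_j(0)|<\varepsilon,\qquad |X_j(\tau)-Z_{j+1}(\tau)|<\varepsilon,\qquad |\tilde y-y|<\varepsilon\ \text{ on }\{0,\tau\}\times J.$$

*Proof.* **The new solution.** Scale the functions of Lemma 3 so that $\Lambda=\log(\chi_+/\chi_-)$ vanishes at $(\tau/2,x_-)$. By (5),
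$$\Lambda_x=w_+-w_-=2\kappa+O(\kappa^{-1}),\qquad \Lambda_t=-(y/3+4\kappa^2)\Lambda_x=-8\kappa^3+O(\kappa).$$
Hence, for large $\kappa$, we have $\Lambda\ge\kappa^3\tau$ at $t=0$ and $\Lambda\le-\kappa^3\tau$ at $t=\tau$. Put
$$w=\partial_x\log(\chi_++\chi_-)=\frac{w_++w_-}{2}+\frac{w_+-w_-}{2}\tanh\frac\Lambda2.$$
Then $\tilde y=y+12w_x$ solves (1), and
$$\tilde y=y+3(w_+-w_-)^2\operatorname{sech}^2(\Lambda/2)+O(\kappa^{-1}). \tag{8}$$
As $\kappa\to\infty$, it follows that $\tilde y\to y$ uniformly on $\{0,\tau\}\times J$. Also $w(0,\cdot)=\kappa+o(1)$ and $w(\tau,\cdot)=-\kappa+o(1)$.

**The new particles.** Extend the function $\psi$ in the definition of the chain to a solution of (5) with $\lambda=0$. It satisfies $\psi_t+(y/3)\psi_x=q_x\psi$, so its zeros are transported by the particles. Thus the $Z_j(t)$ are consecutive zeros of $\psi(t,\cdot)$ for every $t$.

On $(Z_j(t),Z_{j+1}(t))$, the function $\sigma=\psi_x/\psi$ tends to $+\infty$ at the left end and to $-\infty$ at the right end. It satisfies (6) with $\lambda=0$, while $w$ satisfies (6) with $\lambda=\kappa^2$. At any point where $w=\sigma$, subtraction gives
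$$(w-\sigma)_x=\kappa^2,\qquad (w-\sigma)_t=-\kappa^2(y/3+4w_x)=-\kappa^2\tilde y/3.$$
So $w-\sigma$ has exactly one zero $X_j(t)$ in this interval. This zero is smooth in $t$, and $X_j'=\tilde y(t,X_j)/3$.

As $\kappa\to\infty$, we have $\sigma(0,X_j(0))\to+\infty$ and $\sigma(\tau,X_j(\tau))\to-\infty$. Since $\sigma$ does not depend on $\kappa$, this forces $X_j(0)\to Z_j(0)$ and $X_j(\tau)\to Z_{j+1}(\tau)$.

**They form a chain.** Since $y(t,Z_i(t))=3Z_i'(t)>0$, there is $\eta>0$ such that $y\ge\eta$ within distance $\eta$ of the points $Z_i(t)$. If $X_j(t)$ lies in this region, then (8) gives $\tilde y(t,X_j)>0$ for large $\kappa$. Otherwise $\sigma(t,X_j)$ is bounded independently of $\kappa$, and at that point
$$\tilde y=y+12(\kappa^2-q-\sigma^2)>0$$
for large $\kappa$. Hence $X_j'>0$.

Finally, let $\tilde\psi=\psi_x-w\psi$. Then $\tilde\psi_x=-\kappa^2\psi-w\tilde\psi$, and so
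$$\tilde\psi_{xx}=-(\kappa^2+w_x-w^2)\tilde\psi=-(\tilde y/6+1/4)\tilde\psi.$$
The zeros of $\tilde\psi$ in $[Z_0,Z_N]$ are exactly the $X_j$. ∎

**Proposition 5.** *Let $a_0,a_1\in L^2(0,L)$ and $\varepsilon,T>0$. There exist $\tau\in(0,T]$, a smooth solution $v$ of (1) on a rectangle $[0,\tau]\times J$, and a particle $X$ of $v$, such that*
$$X'(t)>0,\qquad [X(t),X(t)+L]\subset\operatorname{int}J\qquad(0\le t\le\tau), \tag{9}$$
*and*
$$\|v(0,X(0)+\cdot)-a_0\|_{L^2(0,L)}+\|v(\tau,X(\tau)+\cdot)-a_1\|_{L^2(0,L)}<\varepsilon.$$

*Proof.* We may assume that $a_0,a_1\in C_c^\infty(0,L)$, extended by zero to $\mathbb R$. The solution of $\psi''+(a_0/6+1/4)\psi=0$ with $\psi(0)=0$, $\psi'(0)=1$ is a sinusoid for $x>L$. It therefore has a zero $d>L$.

Put $V_*=a_0+a_1(\cdot-d)$, and now let $\psi$ solve the same Cauchy problem with $V_*$ in place of $a_0$. This does not change $\psi$ on $[0,d]$. Let $0=z_0<\dots<z_N=d$ be its zeros there.

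We modify $V_*$ so that it is positive at these zeros, without moving them. Fix $\beta\in C_c^\infty(-1,1)$ with $\beta(r)=r^2$ near $0$, and fix $\Gamma>\|V_*\|_\infty$. For small $\ell>0$ set
$$\phi(x)=-\Gamma\ell^2\sum_{j=0}^N\beta\Big(\frac{x-z_j}{\ell}\Big),\qquad V=V_*-6\Big(\phi''+\phi'^2+2\phi'\frac{\psi'}{\psi}\Big).$$
The zeros $z_j$ are simple, and $|\phi'|\le C|x-z_j|$ near them. Hence $V\in C_c^\infty(\mathbb R)$, and $V-V_*$ is bounded uniformly in $\ell$ and supported in a set of measure $O(\ell)$. So $V\to V_*$ in $L^2$ as $\ell\to0$. Moreover,
$$(\psi e^\phi)''+(V/6+1/4)\,\psi e^\phi=0,\qquad V(z_j)=V_*(z_j)+36\Gamma>0.$$
Fix $\ell$ so that $\|V-V_*\|_{L^2}<\varepsilon/4$.

Let $y$ be the smooth solution of (1) on the line with $y(0)=V$ [BS], and let $J=[-1,d+L+1]$. For small $\tau$, the particles $Z_j$ starting at $z_j$ form a chain of length $N$, with $Z_N<d+1$. Also $y(\tau,Z_N(\tau)+\cdot)\to V(d+\cdot)$ uniformly on $[0,L]$ as $\tau\to0$. Fix $\tau\le T$ accordingly small.

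Apply Lemma 4 $N$ times. We obtain a solution $v$ and a particle $X$ with $X'>0$ and $Z_0<X<Z_N$. The points $X(0)$ and $X(\tau)$ are as close as we wish to $0$ and $Z_N(\tau)$. On $\{0,\tau\}\times J$, the function $v$ is as close as we wish to $y$. This proves the proposition. ∎

## 4. Replacing the moving wall by a high-frequency wave

Let $\mathcal R_T\subset L^2(0,L)^2$ be the set of pairs $(y(0),y(t_*))$, where $0<t_*\le T$ and $y$ is a smooth solution of (1) on $[0,t_*]\times[0,L]$ with $y(t,0)=0$.

**Proposition 6.** *Let $v$ be a smooth solution of (1) on $[0,\tau]\times J$, and let $X$ be a particle of $v$ satisfying (9). Then the pair $\big(v(0,X(0)+\cdot),\,v(\tau,X(\tau)+\cdot)\big)$ lies in the closure of $\mathcal R_\tau$.*

We will construct $y$ as $\mathcal M(w)$. The condition $y(t,0)=0$ then reads $w_x+w^2=c$ at $x=0$. The advantage is that the wave, which is large in the variable $y$, is bounded in the variable $w$. We first prove a correction lemma whose constants depend only on such a bound.

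### 4.1. A linear problem

Let $\mathcal Y=L^2((0,\tau)\times(0,L))\times L^2(0,\tau)$. An operator is *causal* if, for each $t$, its output on $(0,t)$ depends only on its input on $(0,t)$.

**Lemma 7.** *There is a bounded causal linear operator $S:\mathcal Y\to\mathcal X_\tau$, commuting with time delays, with the following properties. The function $\rho=S(F,g)$ solves $P\rho=F_x$. If $F,g$ are smooth and vanish near $t=0$, then $\rho$ is smooth and $\rho_x(t,0)=g(t)$. Finally,*
$$\|S(0,g)\|_{L^2_tH^1_x}\le C\|g\|_{L^{3/2}(0,\tau)}. \tag{10}$$

*Proof.* Let $F$ be smooth and vanish near $t=0$. Solve $Pz=F_x$ with zero initial data and zero boundary data (2). Multiplication by $2(1+x)z$ gives
$$\frac{d}{dt}\int_0^L(1+x)z^2+3\int_0^Lz_x^2+z_x(t,0)^2=-2\int_0^LF\,\big(z+(1+x)z_x\big).$$
Hence $\|z\|_{\mathcal X_\tau}+\|z_x(\cdot,0)\|_{L^2}\le C\|F\|_{L^2}$. The map $F\mapsto(z,z_x(\cdot,0))$ extends to all $F\in L^2$ by density.

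For $g\in C_c^\infty(0,\infty)$, let $\hat g$ be its Laplace transform. With $p=1+i\xi$ and the principal cube root, define for $x\ge0$
$$Hg(t,x)=-\frac1{2\pi}\int_{\mathbb R}e^{pt-p^{1/3}x}\,p^{-1/3}\,\hat g(p)\,d\xi.$$
Then $Hg$ is smooth, $PHg=0$ and $(Hg)_x(t,0)=g(t)$. The multiplier is bounded and holomorphic in $\operatorname{Re}p\ge1$, so $H$ is causal.

We have $\operatorname{Re}p^{1/3}\ge|p|^{1/3}/2$. For $g$ supported in $(0,\tau)$, Plancherel's theorem and the embedding $L^{3/2}(\mathbb R)\subset H^{-1/6}(\mathbb R)$ give
$$\|Hg\|^2_{L^2(0,\tau;H^1)}\le C\int|p|^{-1/3}|\hat g(p)|^2\,d\xi\le C\|g\|^2_{L^{3/2}}.$$
For $t\le\tau$, the substitution $\xi=\pm r^3$ gives
$$|Hg(t,x)|\le C\sum_\pm\int_0^\infty e^{-rx/2}\,r\,|\hat g(1\pm ir^3)|\,dr.$$
The Laplace transform is bounded on $L^2(0,\infty)$, so
$$\|Hg(t)\|_{L^2}^2\le C\sum_\pm\int_0^\infty r^2|\hat g(1\pm ir^3)|^2\,dr\le C\|g\|_{L^2}^2.$$
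Thus $H$ extends to a bounded operator $L^2(0,\tau)\to\mathcal X_\tau$. Set $S(F,g)=z+H(g-z_x(\cdot,0))$. ∎

### 4.2. Correcting an approximate solution

**Lemma 8.** *Given $K,c,\tau,L$, there exist $\varepsilon_0,C>0$ with the following property. Let $A$ be smooth on $[0,\tau]\times[0,L]$ with $|A|\le K$. Let $F,g$ be smooth, vanish near $t=0$, and satisfy $\|(F,g)\|_{\mathcal Y}\le\varepsilon_0$. Then there is a smooth $\rho$ such that*
$$P\rho=\partial_x\big(\Phi(A+\rho)-\Phi(A)+F\big),\qquad (\rho_x+2A\rho+\rho^2)|_{x=0}=g, \tag{11}$$
*and*
$$\|\rho\|_{L^2_tH^1_x}\le C\big(\|F\|_{L^2}+\|g\|_{L^{3/2}}+\|g\|_{L^2}^2\big). \tag{12}$$

*Proof.* **Existence.** Define
$$N_1\rho=\big(\Phi'(A)\rho,\,-2A\rho|_{x=0}\big),\qquad N_2(\rho)=\big(6A\rho^2+2\rho^3,\,-\rho^2|_{x=0}\big).$$
By (4), these are continuous polynomial maps $\mathcal X_\tau\to\mathcal Y$. Their bounds depend on $A$ only through $K$. We solve
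$$\rho=S\big((F,g)+N_1\rho+N_2(\rho)\big). \tag{13}$$
By causality, for $t\le\tau$,
$$\|SN_1\rho\|_{\mathcal X_t}^2\le C\int_0^t\|\rho\|_{L^2}\|\rho\|_{H^1}\,dr\le C\|\rho\|_{\mathcal X_t}\Big(\int_0^t\|\rho\|^2_{\mathcal X_r}\,dr\Big)^{1/2}.$$
In the equivalent norm $\sup_te^{-\nu t}\|\rho\|_{\mathcal X_t}$, the operator $SN_1$ therefore has norm at most $C\nu^{-1/4}$. Taking $\nu$ large shows that $I-SN_1$ has a causal inverse, bounded uniformly in $A$.

Since $N_2$ contains only quadratic and cubic terms, the contraction principle gives, for small $\varepsilon_0$, a solution of (13) with $\|\rho\|_{\mathcal X_\tau}\le C\|(F,g)\|_{\mathcal Y}$. By causality, $\rho$ vanishes near $t=0$.

**The estimate.** With $\rho_0=S(0,g)$, equation (13) reads
$$\rho-\rho_0=(I-SN_1)^{-1}S\big((F,0)+N_1\rho_0+N_2(\rho)\big).$$
Here $\|N_1\rho_0\|_{\mathcal Y}\le C\|\rho_0\|_{L^2_tH^1_x}$ and $\|N_2(\rho)\|_{\mathcal Y}\le C\|(F,g)\|_{\mathcal Y}^2$. So (12) follows from (10).

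**Smoothness.** Extend $\rho,F,g$ by zero to $t<0$, and extend $A,F,g$ smoothly to a neighbourhood of $[0,\tau]$. For small $r\ge0$, the delayed function $\rho(\cdot-r)$ solves (13) with $A,F,g$ delayed by $r$.

This equation depends smoothly on $r$. For small $\varepsilon_0$, its derivative with respect to the unknown is invertible at $\rho$. By the implicit function theorem, the continuous map $r\mapsto\rho(\cdot-r)\in\mathcal X_\tau$ is $C^\infty$ for small $r\ge0$. Thus $\partial_t^j\rho\in\mathcal X_\tau$ for every $j$, and $\rho\in C^\infty([0,\tau];H^1)$.

Solving the differential equation in (11) for $\rho_{xxx}$ and iterating shows that $\rho$ is smooth. The boundary condition now follows from (13) and Lemma 7. ∎

### 4.3. Proof of Proposition 6

By Lemma 3, we can fix $c$ and a smooth solution $w_*$ of (7) on $[0,\tau]\times J$ with $\mathcal M(w_*)=v$. We choose a small parameter $\delta$, and then a large frequency $k$. Constants in $O(\cdot)$, and constants $C$, are independent of both. Constants in $O_\delta(\cdot)$ may depend on $\delta$.

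**Step 1: the slow part.** Let $\zeta$ be smooth with values in $[0,1]$, supported in $[2\delta,\tau-2\delta]$, and equal to $1$ on $[3\delta,\tau-3\delta]$. Put
$$b=\zeta\sqrt{X'/3},\qquad X_\delta(t)=X(0)+\int_0^t3b^2,\qquad U(t,x)=w_*(t,X_\delta(t)+x).$$
This is where $X'>0$ is used. Since $X_\delta=X+O(\delta)$, the function $U$ is defined on $[0,\tau]\times[0,L]$ for small $\delta$. Using $v(t,X)=3X'$, we get
$$PU=\partial_x\big(\Phi(U)+3b^2U\big),\qquad (U_x+U^2-c)|_{x=0}=-\tfrac12X'+O(\delta). \tag{14}$$

**Step 2: the wave.** Let $\theta=kx+k^3t$, so that $Pe^{i\theta}=0$. Expanding the cube gives
$$\Phi(U+b\cos\theta)=\Phi(U)+3b^2U+\sum_{n=1}^3\Phi_n\cos n\theta, \tag{15}$$
where
$$\Phi_1=b\,\Phi'(U)+\tfrac32b^3,\qquad \Phi_2=3b^2U,\qquad \Phi_3=\tfrac12b^3.$$
The non-oscillating part of (15) is the flux in (14). To account for the oscillating part, set
$$R=\frac{\alpha\sin\theta}{k}-\frac{\Phi_2\cos2\theta}{3k^2}-\frac{\Phi_3\cos3\theta}{8k^2},\qquad \alpha(t,x)=\frac13\int_0^x\Phi_1(t,x')\,dx'.$$
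Both $PR$ and $\partial_x\sum_n\Phi_n\cos n\theta$ have leading term $-k\sum_n n\Phi_n\sin n\theta$. Also $P(b\cos\theta)=b'\cos\theta$. Therefore
$$P(U+b\cos\theta+R)-\partial_x\Phi(U+b\cos\theta)=\sum_{1\le|n|\le3}c_ne^{in\theta}, \tag{16}$$
with coefficients satisfying $\|c_n\|_{C^1}=O_\delta(1)$. Since $\alpha(t,0)=0$, we also have $R_x(t,0)=O(1/k)$.

**Step 3: the boundary layer.** Let $\mu=e^{-5\pi i/6}$, so that $\mu^3=-i$ and $\operatorname{Re}\mu<-1/2$. The functions
$$E_n=\exp(ink^3t+n^{1/3}\mu kx),\qquad n=1,2,$$
satisfy $PE_n=0$ and $|E_n|\le e^{-kx/2}$. Put $\gamma=1-i/\mu=1-e^{4\pi i/3}$, and note that
$$|\gamma|^2=3.$$
With $g_1=2\gamma bU(t,0)$ and $g_2=\gamma^2b^2/2$, define
$$B=-\operatorname{Re}\Big(\frac{ib}{\mu}E_1+\sum_{n=1}^2\frac{g_nE_n}{n^{1/3}\mu k}\Big),\qquad A=U+b\cos\theta+R+B.$$
Then $|A|\le K$, with $K$ independent of $\delta$ and of $k\ge1$. Moreover, $A=U$ for $t\le2\delta$ and for $t\ge\tau-2\delta$.

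**Step 4: the errors.** Define
$$F=\Phi(A)-\Phi(U+b\cos\theta)-\int_0^x\big(PA-\partial_x\Phi(U+b\cos\theta)\big)\,dx'.$$
Then $F$ is smooth, vanishes near $t=0$, and satisfies
$$PA+F_x=\partial_x\Phi(A). \tag{17}$$
The difference of the first two terms in $F$ is $O(k^{-1}+e^{-kx/2})$. The integral is $O_\delta(1/k)$, by (16), one integration by parts, and the bound $PB=O_\delta(e^{-kx/2})$. Hence $\|F\|_{L^2}=O_\delta(k^{-1/2})$.

At $x=0$, the terms of order $k$ in $A_x$ cancel, and
$$A=U+b\operatorname{Re}(\gamma e^{ik^3t})+O(1/k),\qquad A_x=U_x-\operatorname{Re}\sum_{n=1}^2g_ne^{ink^3t}+O(1/k).$$
By the choice of $g_1,g_2$, the oscillating terms of order one in $A_x+A^2$ also cancel. Using $|\gamma|^2=3$ and (14), we obtain
$$\begin{aligned}(A_x+A^2-c)|_{x=0}&=(U_x+U^2-c)|_{x=0}+\tfrac32b^2+O(1/k)\\&=\tfrac12(\zeta^2-1)X'+O(\delta+1/k).\end{aligned}$$
Let $\zeta_0$ be smooth with values in $[0,1]$, zero near $t=0$ and equal to $1$ for $t\ge\delta$. Put $g=-\zeta_0\,(A_x+A^2-c)|_{x=0}$. The function $\zeta^2-1$ vanishes outside a set of measure $6\delta$. So, choosing $k$ large in terms of $\delta$,
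$$\|F\|_{L^2}\le\delta,\qquad \|g\|_{L^2}\le C\delta^{1/2},\qquad \|g\|_{L^{3/2}}\le C\delta^{2/3}.$$

**Step 5: the exact solution.** For small $\delta$, Lemma 8 gives a smooth $\rho$ with $\|\rho\|_{L^2_tH^1_x}\le C\delta^{2/3}$. By (11) and (17), the function $w=A+\rho$ solves (7), and $w_x+w^2=c$ at $x=0$ for $t\ge\delta$. Thus $y=\mathcal M(w)$ is a smooth solution of (1) with $y(t,0)=0$ for $t\ge\delta$.

The bound on $\rho$ gives times $t_0\in(\delta,2\delta)$ and $t_1\in(\tau-\delta,\tau)$ with $\|\rho(t_i)\|_{H^1}\le C\delta^{1/6}$. At these times $A=U$, so
$$y(t_i)-v(t_i,X_\delta(t_i)+\cdot)=-6(\rho_x+2U\rho+\rho^2)(t_i)=O(\delta^{1/6})\quad\text{in }L^2(0,L).$$
The pair $(y(t_0),y(t_1))$ belongs to $\mathcal R_\tau$ and converges to the required pair as $\delta\to0$. ∎

Propositions 5 and 6 together give the main step of the proof.

**Corollary 9.** *For every $T>0$, the set $\mathcal R_T$ is dense in $L^2(0,L)\times L^2(0,L)$.*

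## 5. Local controllability along a trajectory

This section follows the compactness–uniqueness method of [R97]. We need a unique continuation result of Saut–Scheurer type [SS] at low regularity, so we include a proof.

**Lemma 10.** *Let $\varphi\in L^2(0,\tau;H^1(0,\infty))$ vanish for $x>L$ and solve $P\varphi+a\varphi_x=0$ on $(0,\tau)\times(0,\infty)$, with $a$ bounded. Then $\varphi=0$.*

*Proof.* We first show that $\varphi_{xx}\in L^2_{\rm loc}$. Let $r$ and $G$ be mollifications of $\varphi_x$ and $-a\varphi_x$, so that $Pr=G_x$. Let $p=\vartheta(t)(x-\eta)_+^4$, where $\eta>0$ and $0\le\vartheta\in C_c^\infty(0,\tau)$. Multiplication by $2pr$ gives
$$3\iint p_xr_x^2=\iint(p_t+p_{xxx})r^2-2\iint G\,(pr_x+p_xr).$$
Since $p^2\le Cp_x$ for $x\le L+1$, the left side is bounded uniformly in the mollification. This proves the claim.

Next we use Trèves' inequality: for $s>0$ and compactly supported $z$ with $z,z_x,Pz\in L^2(\mathbb R^2)$,
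$$24s^2\iint e^{sx^2}z_x^2\le\iint e^{sx^2}(Pz)^2. \tag{18}$$
To verify it, we may assume that $z$ is smooth. Put $Z=e^{sx^2/2}z$ and $D=\partial_x-sx$. From $[D^*,D]=2s$ we get
$$[D^{*3},D^3]=18sD^2D^{*2}+72s^2DD^*+48s^3.$$
Therefore
$$\|(\partial_t+D^3)Z\|^2\ge\langle[D^{*3},D^3]Z,Z\rangle\ge24s^2\big(\|D^*Z\|^2+2s\|Z\|^2\big)=24s^2\|DZ\|^2,$$
which is (18).

Fix $t_0\in(0,\tau)$ and set $z(t,x)=\varphi(t,x+M(t-t_0)^2)$ for $x>0$. For large $M$, this function vanishes for $t$ near $0$ and $\tau$. It satisfies $|Pz|\le C|z_x|$. Let $\chi(x)$ be smooth, equal to $0$ for $x\le\eta$ and to $1$ for $x\ge2\eta$. Then
$$|P(\chi z)|\le C|(\chi z)_x|+|G_\eta|,$$
where $G_\eta\in L^2$ is supported in $\eta\le x\le2\eta$. By (18),
$$(24s^2-2C^2)\iint e^{sx^2}(\chi z)_x^2\le2e^{4s\eta^2}\|G_\eta\|_{L^2}^2.$$
Letting $s\to\infty$ gives $z_x=0$, and hence $z=0$, for $x>2\eta$. Since $\eta$ and $t_0$ are arbitrary, $\varphi=0$. ∎

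**Lemma 11.** *Let $\bar y\in C([0,\tau];H_0^1(0,L))$ be a trajectory. Any two states sufficiently close in $L^2$ to $\bar y(0)$ and $\bar y(\tau)$, respectively, are joined in time $\tau$ by a trajectory with $h_0=0$, $h_1\in C_c^\infty(0,\tau)$ and $h_2\in L^2(0,\tau)$.*

*Proof.* Put $a=1+\bar y$. The linearized system is
$$Pz+(az)_x=0,\qquad z(0)=0,\qquad z(t,0)=0,\quad z(t,L)=h_1,\quad z_x(t,L)=h_2.$$
Write $z(\tau)=\mathcal L(h_1,h_2)$. We show that $\mathcal L:C_c^\infty(0,\tau)\times L^2(0,\tau)\to L^2(0,L)$ is onto.

For $\varphi^1\in L^2$, let $\varphi\in\mathcal X_\tau$ solve the backward problem
$$P\varphi+a\varphi_x=0,\qquad \varphi(\tau)=\varphi^1,\qquad \varphi(t,0)=\varphi_x(t,0)=\varphi(t,L)=0.$$
It is well posed by reflection. If $Pz+(az)_x=f$, with $z(0)=0$ and boundary data $(0,0,h_2)$, then
$$\int_0^Lz(\tau)\varphi^1\,dx=\int_0^\tau h_2\,\varphi_x(t,L)\,dt+\iint f\varphi. \tag{19}$$
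We also have $\frac d{dt}\|\varphi\|_{L^2}^2=\varphi_x(t,L)^2-2\int a\varphi\varphi_x$. Both identities follow from integration by parts and (W1).

Integrate the second identity from $t$ to $\tau$, average over $t$, and use $\|\varphi_x\|_{L^2_{t,x}}\le C\|\varphi^1\|_{L^2}$. This gives
$$\|\varphi^1\|_{L^2}\le C\big(\|\varphi_x(\cdot,L)\|_{L^2(0,\tau)}+\|\varphi\|_{L^2_{t,x}}\big).$$
The map $\varphi^1\mapsto\varphi\in L^2_{t,x}$ is compact by the Aubin–Lions lemma. Hence $\varphi^1\mapsto\varphi_x(\cdot,L)$ has closed range and finite-dimensional kernel. By (19), its adjoint is $\mathcal L(0,\cdot)$, whose range is therefore closed and of finite codimension. It remains to show that the range of $\mathcal L$ is dense.

Let $\varphi^1$ be orthogonal to this range. For $x>L$, extend $\varphi$ by $0$ and $a$ by $1$. Let $\zeta\in C_c^\infty((0,\tau)\times(0,\infty))$. On $(0,\tau)\times(0,L)$, write $\zeta=z_1+z_2$, where $z_1$ solves the linearized system with the boundary data of $\zeta$. Then $z_2$ has zero initial and boundary data, and source $f=P\zeta+(a\zeta)_x$.

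Since $z_2(\tau)=-z_1(\tau)$ is orthogonal to $\varphi^1$, identity (19) gives $\iint f\varphi=0$. Thus the extended $\varphi$ solves $P\varphi+a\varphi_x=0$ on $(0,\tau)\times(0,\infty)$. Lemma 10 gives $\varphi=0$, so $\varphi^1=0$.

Therefore $\mathcal L$ is onto. It remains onto when $h_1$ is restricted to a suitable finite-dimensional space $E\subset C_c^\infty(0,\tau)$. The nonlinear map
$$L^2(0,L)\times E\times L^2(0,\tau)\ni(y(0),h_1,h_2)\longmapsto(y(0),y(\tau))$$
is smooth near the data of $\bar y$, and its differential there is surjective. Its image therefore contains a neighbourhood of $(\bar y(0),\bar y(\tau))$. ∎

## 6. Proof of Theorem 1

Call a trajectory *admissible* if $h_0=0$ and $h_1$ is piecewise smooth. We first show that any $y_0$ can be joined to any $y_1$ by an admissible trajectory of duration at most $T/2$.

Solve (1)–(2) on $[0,T/6]$ from $y_0$, with zero boundary data. The solution belongs to $H_0^1$ at almost every time. By (W2), it lies in $C([t',T/6];H^1_0)$ for some $t'<T/6$. By Lemma 11, there is a nonempty open set $\mathcal O_0\subset L^2$, every point of which is reached from $y_0$ in time $T/6$ by an admissible trajectory.

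Next, solve the same problem from $y_1(L-\cdot)$ and reflect the solution. This gives a trajectory with zero Dirichlet data that ends at $y_1$. It is continuous with values in $H_0^1$ on an initial time interval. By Lemma 11, there is a nonempty open set $\mathcal O_1\subset L^2$, every point of which is steered to $y_1$ in time $T/6$ by an admissible trajectory.

By Corollary 9, the set $\mathcal R_{T/6}$ meets $\mathcal O_0\times\mathcal O_1$. Concatenating the three trajectories proves the claim.

To obtain duration exactly $T$, steer $y_0$ to $0$, stay at $0$ as long as needed, and then steer $0$ to $y_1$. The statement with $h_1=0$ follows by reflection. ∎

## 7. Proof of Theorem 2

Equation (3) is globally well posed in $H^s$, for $s\ge0$ and mean-zero $f\in L^2_tH^s$. Uniqueness holds in a Bourgain space which, for $s=0$, contains $C_tH^3\cap C^1_tL^2$ [Bo, LRZ].

Constants are stationary, and (3) is reversible under $(t,x)\mapsto(T-t,-x)$. It therefore suffices to steer $u_0$ to its mean $m$ in an arbitrarily short time, for every $\omega$. Write $u(t,x)=m+\tilde u(t,x-mt)$. For short times, the translates by $mt$ of a small arc inside $\omega$ stay in a compact subset of $\omega$. So we may assume that $m=0$.

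Fix $0\le\beta\in C_c^\infty(\omega)$ with $\int\beta=1$. Put $Gh=\beta\,(h-\int\beta h)$ and $W(t)=e^{-t\partial_x^3}$. We use two known facts about mean-zero functions.

**(T1)** For every $\tau>0$, every sufficiently small state in $H^s$ can be steered to $0$ in time $\tau$ by a force $Gh$ with $h\in L^2_tH^s$ [RZ96].

**(T2)** There are Bourgain spaces $Y\subset C([0,\tau];H^s)$ and $Z$, and an exponent $\nu>0$, such that
$$\Big\|W(t)u_0+\int_0^tW(t-r)F(r)\,dr\Big\|_Y\le C\big(\|u_0\|_{H^s}+\|F\|_Z\big),$$
$$\|(uv)_x\|_Z\le C\tau^\nu\|u\|_Y\|v\|_Y,\qquad \|F\|_Z\le C_\epsilon\tau^{1/2-\epsilon}\|F\|_{L^2_tH^s}\quad(0<\epsilon<\tfrac12).$$
All constants, including that of the embedding, are independent of $\tau\le1$. See [Bo, LRZ], or the summary in [CXZZ, §2.1].

**Step 1: making the state regular.** For $u\in Y$, set
$$\phi_u=-u_0+\int_0^\tau W(-r)(uu_x)(r)\,dr,\qquad f_u(t)=\frac{2\pi}{\tau}GW(t)\phi_u.$$
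Consider the map
$$u\longmapsto W(t)u_0+\int_0^tW(t-r)(f_u-uu_x)(r)\,dr.$$
By (T2), the norm of the image is at most $C\tau^{-\epsilon}(\|u_0\|_{H^s}+\tau^\nu\|u\|_Y^2)$. On the ball of radius $2C\tau^{-\epsilon}\|u_0\|_{H^s}$, the Lipschitz constant is $O(\tau^{\nu-2\epsilon})$. For $\epsilon<\nu/2$ and small $\tau$, the map therefore has a fixed point $u$. This function solves (3) with force $f_u$, and
$$W(-\tau)u(\tau)=\mathcal K\phi_u,\qquad \mathcal K=\frac{2\pi}\tau\int_0^\tau W(-t)GW(t)\,dt-I.$$
The Fourier matrix of $G$ is $\hat\beta(n-l)-2\pi\hat\beta(n)\hat\beta(-l)$, and $\hat\beta(0)=1/(2\pi)$. Since $|n^3-l^3|\ge\frac34n^2$ for $n\ne l$, we get
$$|\mathcal K_{nl}|\le C_\tau\, n^{-2}|\hat\beta(n-l)|+C|\hat\beta(n)\hat\beta(-l)|\qquad(n,l\neq0).$$
Thus $\mathcal K$ maps $H^s$ to $H^{s+2}$, and $u(\tau)\in H^{s+2}$. We repeat this step finitely many times, in an arbitrarily short total time. We may then assume that $u_0\in H^j$ for an integer $j\ge s+3$.

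**Step 2: control on an arc.** Let $I$ be a proper open arc, identified with an interval, and let $\tau>0$. A function $y$ solves (1) if and only if $1+y$ solves (3) with $f=0$. Theorem 1 gives a trajectory $y$ on $[0,\tau]\times I$ from $u_0-1$ to $-1$. Extend it by $-1$ on $[\tau,2\tau]$.

The space $C_c^\infty(0,\tau)$ is dense in $H^{1/3}(0,\tau)$ and in $L^2(0,\tau)$. We can therefore approximate the boundary data of $y$ by smooth data that are $H^j$-compatible with $u_0-1$ and equal $(-1,-1,0)$ on $[\tau,2\tau]$. The corresponding trajectories $y^n$ lie in $C_tH^j$ and converge to $y$ in $\mathcal X_{2\tau}$.

Along a subsequence, $y^n(t')\to-1$ in $H^1$ at some $t'\in(\tau,2\tau)$. By (W2), $y^n\to-1$ in $L^2(t',2\tau;H^2)$. Iterating this argument gives $y^n(2\tau)\to-1$ in $H^j$ along a subsequence.

Hence the unforced equation (3) has solutions on $[0,2\tau]\times I$, of class $C_tH^j\cap C_t^1H^{j-3}$, which start at $u_0|_I$ and end arbitrarily close to $0$ in $H^j(I)$.

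**Step 3: gluing.** Cover $\mathbb T$ by two proper open arcs $I_1,I_2$ with $\overline{I_2}\subset\omega$. Let $\chi_1,\chi_2$ be a subordinate partition of unity, and let $u^{(1)},u^{(2)}$ be solutions from Step 2 on these arcs. Put
$$\bar u=\chi_1u^{(1)}+\chi_2u^{(2)},\qquad u=\bar u-\beta\int_{\mathbb T}\bar u\,dx,\qquad f=u_t+u_{xxx}+uu_x.$$
Then $u(0)=u_0$, both $u$ and $f$ have zero mean, and $f\in C_tH^s$. Outside $\overline{I_2}\cup\operatorname{supp}\beta$ we have $u=u^{(1)}$, so $f=0$ there. Finally, $u(2\tau)$ is as small as we wish in $H^s$, and (T1) steers it to $0$ in a further time $\tau$. Since $\tau$ is arbitrary, the theorem follows. ∎
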